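\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of the higher dimensional FUP]{A short proof of the higher dimensional fractal uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the fractal uncertainty principle of Han and Schlag, including its explicit exponent. No damping functions and no form of the Beurling-Malliavin theorem are used. Instead, Jensen's inequality in a half-plane yields a three-ball inequality for functions with sparse Fourier support, and an integration over scales turns this into power decay. The same argument proves the theorem of Bourgain and Dyatlov, and Cohen's theorem on line porous sets with an improved exponent.
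\end{abstract}

\maketitle

\section{Introduction}

The fractal uncertainty principle (FUP) on the line is the following theorem of Bourgain and Dyatlov~\cite{BD}.

\begin{theorem}\label{thm:BD}
For $0<\delta<1$ and $C_R\ge1$ there are $\beta,C>0$ with the following property. If $N\ge1$, and the sets $X\subset[-1,1]$ and $Y\subset[-N,N]$ are $\delta$-regular with constant $C_R$, the first on scales $N^{-1}$ to $1$ and the second on scales $1$ to $N$, then
\[
\supp(\hat f)\subset Y\quad\Longrightarrow\quad \|f\|_{L^2(X)}\le CN^{-\beta}\|f\|_{L^2(\R)} .
\]
\end{theorem}

Regular sets are recalled in Definition~\ref{def:reg}. Jin and Zhang~\cite{JZ} found an explicit $\beta$, and Dyatlov and Jin~\cite{DJ} recast the theorem in terms of porosity. In $\R^d$ the direct analogue fails for neighborhoods of orthogonal subspaces. Han and Schlag~\cite{HS} proved it when $Y$ is a product of one-dimensional regular sets. Cohen~\cite{Coh} then identified porosity of $Y$ on lines as a sufficient condition; see also~\cite{Dya}, and~\cite{JZZ} for the size of the exponent.

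These proofs have three stages. A multiplier theorem of Beurling-Malliavin type first provides {\it damping functions}, which have compact support and a Fourier transform that decays almost exponentially on $Y$. This rests on outer functions in \cite{JZ,HS}, and on plurisubharmonic functions and H\"ormander's $\bar\partial$-theorem in~\cite{Coh}. Next comes a unique continuation estimate for functions with such Fourier decay, obtained from harmonic measure in~\cite{BD} and from Cartan sets in~\cite{HS}. An induction on scales completes the argument. Jaye and Mitkovski~\cite{JM} treat the second stage by quasi-analyticity, but keep the first. Over $\mathbb Q_p$ there is a short proof~\cite{BF}, which depends on the arithmetic of that field.

The purpose of this paper is to dispense with the first stage and to replace the other two by short direct arguments. The only input from complex analysis is Jensen's inequality~\eqref{eq:jensen} for the Hardy space of a half-plane.

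\medskip

We turn to the statements. Let $d\ge1$, $N\ge1$, $0<\delta<d$ and $0<\delta_1<1$. The set $X\subset[-1,1]^d$ is assumed to be $\delta$-regular with constant $C_R$ on scales $N^{-1}$ to $1$. The set $Y\subset[-N,N]^d$ is a product
\begin{equation}\label{eq:Y}
Y=\Big\{\sum_{i=1}^d\xi_i\vec e_i \;:\; \xi_i\in Y_i\Big\}
\end{equation}
along unit vectors $\vec e_i$ with $|\det(\vec e_1,\dots,\vec e_d)|\ge\eps_0>0$. Each factor $Y_i\subset[-2N,2N]$ is $\delta_1$-regular with constant $C_R$ on scales $1$ to $N$.

\begin{theorem}\label{thm:main}
For such $X$ and $Y$, every $f\in L^2(\R^d)$ with $\supp(\hat f)\subset Y$ satisfies
\[
\|f\|_{L^2(X)}\le 2N^{-\beta}\|f\|_2,
\]
where, with a constant $C_0=C_0(d)\ge1$,
\begin{equation}\label{eq:beta}
\beta=\exp\Big\{-\exp\Big[C_0\,\eps_0^{-2}\,(128\,C_R^2)^{\frac{2}{1-\delta_1}}\,\frac{\log(2C_R)}{d-\delta}\Big]\Big\}.
\end{equation}
Moreover, with $\iota=\eps_0/(128\,C_0)$,
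\begin{equation}\label{eq:betaHS}
\beta\ge\exp\Big\{-\exp\Big[\Big(\frac{C_R^2}{\iota\,\delta_1(1-\delta_1)}\Big)^{\frac{2d+2-2\delta}{(1-\delta_1)(d-\delta)}}\Big]\Big\}.
\end{equation}
\end{theorem}

This is \cite[Theorem~1.2]{HS}, here with an absolute constant and for all $N\ge1$. In the 2018 text of~\cite{HS} the power in \eqref{eq:betaHS} is printed with its value for $d=2$ in every dimension. Our bound implies the printed one whenever $\delta<2$, and thus always in the plane. For $\delta\ge2$ the printed formula has to be corrected, and \eqref{eq:betaHS} is its $d$-dimensional form; see Remark~\ref{rmk:exponent}. The case $d=1$ gives Theorem~\ref{thm:BD}.

We also recover the other two results of~\cite{HS}.

\begin{corollary}\label{cor:union}
Let $X$ and $\beta$ be as in Theorem~\ref{thm:main}. If $\supp(\hat f)$ is covered by $m$ sets of the form~\eqref{eq:Y} with the same parameters $\eps_0,\delta_1,C_R$, then
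\[
\|f\|_{L^2(X)}\le 2\sqrt m\,N^{-\beta}\|f\|_2 .
\]
\end{corollary}

\begin{theorem}\label{thm:distort}
Let $\Phi$ be a smooth diffeomorphism of $[-N,N]^d$ with
\[
\|D\Phi\|_\infty+\|D\Phi^{-1}\|_\infty+N\|D^2\Phi\|_\infty\le D_0 .
\]
Then the conclusion of Theorem~\ref{thm:main} holds for $\supp(\hat f)\subset\Phi(Y)$, once the number $128$ is replaced by a constant depending on $d,\eps_0,D_0$.
\end{theorem}

The product structure serves only to check that $Y$ has gaps on every line. Hence Cohen's theorem comes at no extra cost. Following~\cite{Coh}, a set $Z$ is {\it $\nu$-porous on balls} from scales $\alpha_0$ to $\alpha_1$ if every ball of diameter $R\in(\alpha_0,\alpha_1)$ contains a point at distance at least $\nu R$ from $Z$. It is {\it $\nu$-porous on lines} if the same holds for every line segment of length $R\in(\alpha_0,\alpha_1)$.

\begin{theorem}\label{thm:cohen}
Let $0<h<1$ and $0<\nu\le\frac13$. Suppose that $X\subset\R^d$ is $\nu$-porous on balls from scales $h$ to $1$, and that $Y\subset[-h^{-1},h^{-1}]^d$ is $\nu$-porous on lines from scales $1$ to $h^{-1}$. If $f\in L^2(\R^d)$ and $\supp(\hat f)\subset Y$, then
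\[
\|f\|_{L^2(X)}\le2h^\beta\|f\|_2,\qquad \beta=\exp\big\{-\exp\big[C(d)\,\nu^{-4}|\log\nu|^2\big]\big\}.
\]
\end{theorem}

In the exponent of~\cite{JZZ}, the inner bracket is $(C\nu^{-2}|\log\nu|)^{C\nu^{-1}|\log\nu|}$. Theorem~\ref{thm:cohen} therefore removes one exponential.

\medskip

Section~\ref{sec:half} shows that smallness on a half-space extends a little beyond its boundary if the Fourier support has gaps in the normal direction. Section~\ref{sec:ball} passes from half-spaces to balls, and contains the main point of the paper. We localize at scale $\theta$ near a point of the unit sphere. The half-space estimate then gains a distance proportional to $\theta$, whereas the curvature of the sphere costs only $\theta^2$. Section~\ref{sec:fup} deduces a general FUP, and Section~\ref{sec:geom} checks its hypotheses in the situations above.

The individual devices are classical. Lemma~\ref{lem:half} is a two-constants estimate, proved like the Logvinenko-Sereda theorem in~\cite{HJ}. Cutting a function where it is small and viewing one half in a Hardy space is the idea behind Beurling's gap theorem~\cite[Chapter~VII]{Koo}. The use of curvature comes from Holmgren's uniqueness theorem, and our powers of a fixed bump are modelled on the cutoffs of Ehrenpreis; see \cite[Sections~8.4--8.6]{Hor}. Controlling $f$ by its mass in the holes of $X$ on every scale is the strategy of~\cite{BD}, which we carry out by a variant of Widman's hole filling~\cite{Wid}. The idea of imposing a condition on $Y$ along all lines is Cohen's.

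\medskip

We write $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$ and $Z(t)=\{x:\dist(x,Z)\le t\}$. Balls $B(x,r)$ are open and Euclidean. On a segment, $|\cdot|$ denotes one-dimensional measure. Constants $C\ge1$ depend only on $d$ unless stated otherwise, and may change from line to line.

\section{$L^2$ localization in one direction}\label{sec:half}

For $\ell>0$ let $P_\ell(\xi)=\frac1\pi\frac{\ell}{\xi^2+\ell^2}$. Suppose that $u\in L^2(\R)$ is nonzero and vanishes on $(-\infty,0)$, and put $u_\ell(x)=e^{-2\pi\ell x}u(x)$. Then $\hat u$ lies in the Hardy space $H^2$ of the lower half-plane, and $\widehat{u_\ell}(\xi)=\hat u(\xi-i\ell)$. Jensen's inequality \cite[Chapter~II, Section~4]{Gar} states that $\log|\hat u|$ is integrable against $P_\ell$ and that
\begin{equation}\label{eq:jensen}
\log|\widehat{u_\ell}|\le P_\ell*\log|\hat u|\qquad\text{on }\R .
\end{equation}

\begin{lemma}\label{lem:half}
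Let $\omega\in\R^d$ be a unit vector, $a\in\R$, $\ell>0$, and $\gamma,\eps\in(0,1]$. Let $\Sigma\subset\R^d$ be a closed set with $|\tau\setminus\Sigma|\ge\gamma\ell$ for every segment $\tau$ of length $\ell$ parallel to $\omega$. Assume that
\[
\supp(\hat g)\subset\Sigma,\qquad\|g\|_2\le1,\qquad\|g\|_{L^2(x\cdot\omega<a)}\le\eps .
\]
Then for all $\sigma>0$,
\[
\|g\|_{L^2(x\cdot\omega<a+\sigma)}\le2e^{2\pi\ell\sigma}\eps^{\gamma/4}.
\]
\end{lemma}

\begin{proof}
After a rotation and a translation, $x\cdot\omega=x_1$ and $a=0$. Put $u=\one_{\{x_1>0\}}g$ and $u_\ell=e^{-2\pi\ell x_1}u$. Since $\|u-g\|_2\le\eps$ and $\hat g=0$ off $\Sigma$, we have $\|\hat u\|_{L^2(\R^d\setminus\Sigma)}\le\eps$. Define $W=1$ on $\Sigma$ and $W=\eps^{-2}$ off $\Sigma$. Then
\[
\int_{\R^d}W|\hat u|^2\,d\xi\le2 .
\]
Let $*$ denote convolution in the variable $\xi_1$ alone. Since $P_\ell\ge(4\ell)^{-1}$ on $[-\ell/2,\ell/2]$, the hypothesis on $\Sigma$ gives $P_\ell*\log W\ge\frac\gamma4\log\eps^{-2}$ everywhere.

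For almost every $(\xi_2,\dots,\xi_d)$, the partial Fourier transform of $u$ in $(x_2,\dots,x_d)$ is an $L^2$ function of $x_1$ vanishing for $x_1<0$. By \eqref{eq:jensen} and the convexity of the exponential,
\[
|\widehat{u_\ell}|^2\le\exp\big(P_\ell*\log(W|\hat u|^2)-P_\ell*\log W\big)\le\eps^{\gamma/2}\,P_\ell*(W|\hat u|^2)
\]
almost everywhere. (On lines where $\hat u$ vanishes identically, so does $\widehat{u_\ell}$.) Integration over $\R^d$ gives $\|u_\ell\|_2^2\le2\eps^{\gamma/2}$. Therefore
\[
\|g\|^2_{L^2(x_1<\sigma)}\le\eps^2+e^{4\pi\ell\sigma}\|u_\ell\|_2^2\le3e^{4\pi\ell\sigma}\eps^{\gamma/2}.\qedhere
\]
\end{proof}

\section{$L^2$ localization on balls}\label{sec:ball}

Our condition on the Fourier support is a two-parameter form of porosity on lines.

\begin{definition}\label{def:sparse}
Let $K\ge1$ and $0<\gamma\le1$. A set $Y\subset\R^d$ is {\it $(K,\gamma)$-sparse} if
\[
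|\tau\setminus Y(t)|\ge\gamma|\tau|
\]
for every $t\ge1$ and every line segment $\tau$ of length $Kt$.
\end{definition}

If $Y$ is $(K,\gamma)$-sparse, then so is $rY$ for $0<r\le1$. Also, $Y(1)$ is $(2K,\gamma)$-sparse, because its $t$-neighborhood lies in $Y(2t)$ for $t\ge1$.

Fix a function $\phi$ on $\R^d$ whose Fourier transform is smooth, compactly supported, nonnegative and of integral $1$. After a dilation we may assume that $|\phi(x)|\le e^{-1}$ for $|x|\ge1$. Choose $b=b(d)\ge1$ with $\supp(\hat\phi)\subset B(0,b)$. By Fourier inversion,
\begin{equation}\label{eq:phi}
1-2\pi b|x|\le|\phi(x)|\le1\qquad\text{for all }x\in\R^d .
\end{equation}

\begin{lemma}\label{lem:grow}
Let $Y$ be $(K,\gamma)$-sparse, and put $\theta=\gamma/(400\,bK)$. If $\supp(\hat f)\subset Y$ and $\|f\|_2\le1$, then for $0<r\le1$,
\[
\|f\|_{L^2(B(0,(1+\theta^2)r))}\le G\,\|f\|_{L^2(B(0,r))}^{\gamma/8},\qquad G:=C\theta^{-d}.
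\]
\end{lemma}

\begin{proof}
Replacing $f$ by $r^{d/2}f(r\,\cdot)$ and $Y$ by $rY$, we may take $r=1$. Let $n\ge0$ be an integer with $\|f\|_{L^2(B(0,1))}\le e^{-n}$. We claim that for every unit vector $\omega$,
\begin{equation}\label{eq:cap}
\|f\|_{L^2(B(\omega,2\theta^2))}\le4e^{-\gamma n/8}.
\end{equation}
This is trivial for $n=0$. For $n\ge1$ set
\[
g(x)=\phi\Big(\frac{x-\omega}{\theta}\Big)^nf(x),\qquad t=\frac{bn}{\theta}\ge1 .
\]
Then $|g|\le|f|$ and $\supp(\hat g)\subset Y(t)$. If $x\cdot\omega<1-\theta^2$ and $|x|\ge1$, then
\[
|x-\omega|^2\ge2-2x\cdot\omega>\theta^2,
\]
so that $|g(x)|\le e^{-n}|f(x)|$. On $B(0,1)$ we use the smallness of $f$ instead. Together these give
\[
\|g\|_{L^2(x\cdot\omega<1-\theta^2)}\le2e^{-n}.
\]
Apply Lemma~\ref{lem:half} to $g/2$, with $\Sigma=Y(t)$, $\ell=Kt$, $\eps=e^{-n}$, $a=1-\theta^2$ and $\sigma=3\theta^2$. Since $B(\omega,2\theta^2)\subset\{x\cdot\omega<a+\sigma\}$, we obtain
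\[
\|g\|_{L^2(B(\omega,2\theta^2))}\le4\exp\big(6\pi bK\theta n-\gamma n/4\big).
\]
On this ball, \eqref{eq:phi} gives $|g|\ge(1-4\pi b\theta)^n|f|\ge e^{-8\pi b\theta n}|f|$. As $14\pi bK\theta\le\gamma/8$, the claim \eqref{eq:cap} follows.

The shell $1\le|x|<1+\theta^2$ is covered by at most $C\theta^{-2d}$ balls $B(\omega,2\theta^2)$ with $|\omega|=1$. Summing the squares of \eqref{eq:cap} and adding the contribution of $B(0,1)$ yields
\[
\|f\|_{L^2(B(0,1+\theta^2))}\le C\theta^{-d}e^{-\gamma n/8}.
\]
If $f$ vanishes on $B(0,1)$, let $n\to\infty$. Otherwise take the largest admissible $n$, for which $e^{-n}\le e\,\|f\|_{L^2(B(0,1))}$.
\end{proof}

Iterating the lemma gives a three-ball inequality, with all of $\R^d$ as the largest ball.

\begin{prop}\label{prop:three}
Let $Y,\theta,G$ be as in Lemma~\ref{lem:grow}, and let $0<\lambda\le\frac12$. There is $\kappa=\kappa(\theta,\gamma,\lambda)\in(0,1)$ with
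\begin{equation}\label{eq:kappa}
\log(1/\kappa)\le3\theta^{-2}\log(8/\gamma)\log(1/\lambda)
\end{equation}
such that every $f\in L^2(\R^d)$ with $\supp(\hat f)\subset Y$ satisfies
\begin{equation}\label{eq:three}
\|f\|_{L^2(B(0,1))}\le G^2\,\|f\|_{L^2(B(0,\lambda))}^{\kappa}\|f\|_2^{1-\kappa}.
\end{equation}
Consequently, for $0<\eta\le1$ and $A=(G^4/\eta)^{1/\kappa}$,
\begin{equation}\label{eq:linear}
\|f\|^2_{L^2(B(0,1))}\le A\|f\|^2_{L^2(B(0,\lambda))}+\eta\|f\|_2^2 .
\end{equation}
\end{prop}

\begin{proof}
Normalize $\|f\|_2=1$. Let $m$ be the least integer with $\lambda(1+\theta^2)^m\ge1$, so that $m\le3\theta^{-2}\log(1/\lambda)$. Put $\kappa=(\gamma/8)^m$ and apply Lemma~\ref{lem:grow} with $r=\lambda(1+\theta^2)^j$ for $j=0,\dots,m-1$. The powers of $G$ add up to at most $\sum_{j\ge0}(\gamma/8)^j\le2$, which proves \eqref{eq:three}.

The bound \eqref{eq:linear} is trivial if $\|f\|^2_{L^2(B(0,\lambda))}\ge A^{-1}$. Otherwise its left-hand side is at most $G^4A^{-\kappa}=\eta$, by \eqref{eq:three}.
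\end{proof}

\section{FUP assuming sparseness of $Y$}\label{sec:fup}

\begin{definition}\label{def:porous}
Let $0<\lambda\le\frac12$ and $h>0$. A nonempty set $X\subset\R^d$ has {\it $\lambda$-holes down to scale $h$} if for all $x\in\R^d$ and $h\le r\le1$ there is a point $y$ with $|y-x|\le r/2$ and $\dist(y,X)\ge2\lambda r$.
\end{definition}

\begin{theorem}\label{thm:general}
Suppose that $X$ has $\lambda$-holes down to scale $h$ and that $Y$ is $(K,\gamma)$-sparse. Then every $f\in L^2(\R^d)$ with $\supp(\hat f)\subset Y$ satisfies
\[
\|f\|_{L^2(X(h))}\le\sqrt2\,h^\beta\|f\|_2,
\]
where
\[
\beta=\exp\{-\exp(C\Lambda)\},\qquad\Lambda=(K/\gamma)^2\log(2/\gamma)\log(1/\lambda).
\]
\end{theorem}

\begin{proof}
We may assume $h\le1$. Write $\rho(x)=\dist(x,X)$. Let $\theta,G,\kappa,A$ be the constants of Proposition~\ref{prop:three} for $(2K,\gamma)$-sparse sets, with $\eta=\eta(d)$ to be chosen below.

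\smallskip\noindent{\it Step 1. One scale.}
Let $w(x)=2\phi(x/(4\pi b))$. This is a Schwartz function with $\supp(\hat w)\subset B(0,1)$ and $|w|\le2$, and $|w|\ge1$ on $B(0,1)$. Fix $h\le r\le1$. For any $y\in\R^d$, the Fourier transform of $x\mapsto w(x)f(y+rx)$ is supported in $(rY)(1)$, which is $(2K,\gamma)$-sparse. Hence \eqref{eq:linear} gives
\begin{equation}\label{eq:oneball}
\int_{B(y,r)}|f|^2\le4A\int_{B(y,\lambda r)}|f|^2+\eta\int_{\R^d}\Big|w\Big(\frac{x-y}{r}\Big)\Big|^2|f(x)|^2\,dx .
\end{equation}

Let $\{x_j\}$ be a maximal subset of $X(r)$ with mutual distances at least $r/2$. Let $y_j$ be the point that Definition~\ref{def:porous} associates with $x_j$. The balls $B(y_j,r)$ cover $X(r)$. The balls $B(y_j,\lambda r)\subset B(x_j,r)$ overlap at most $C$ times, and on each of them $\lambda r\le\rho\le2r$. Since $\rho(x)\le r+|x-x_j|$ and the points $x_j$ are separated, we also have
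\[
\sum_j\Big|w\Big(\frac{x-y_j}{r}\Big)\Big|^2\le C\sum_j\Big(1+\frac{|x-x_j|}{r}\Big)^{-d-2}\le C\min\Big(1,\frac r{\rho(x)}\Big).
\]
Summing \eqref{eq:oneball} over $y=y_j$, we find a constant $C_1=C_1(d)\ge1$ such that
\begin{equation}\label{eq:onescale}
\int_{\{\rho\le r\}}|f|^2\le C_1A\int_{\{\lambda r\le\rho\le2r\}}|f|^2+C_1\eta\int_{\R^d}\min\Big(1,\frac r\rho\Big)|f|^2 .
\end{equation}

\smallskip\noindent{\it Step 2. Integration over scales.}
Choose
\[
\eta=\frac1{8C_1},\qquad s=\frac1{8C_1A\log(2/\lambda)}\le\frac12 .
\]
Let $\mu$ be the measure $s\,r^{-1-s}\,dr$ on $[h,\infty)$, and put $\rho_h=\max(\rho,h)$. At each point of $\R^d$,
\begin{align*}
\mu\{r:\rho\le r\}&=\rho_h^{-s},\\
\mu\{r:\lambda r\le\rho\le2r\}&\le\int_{\rho_h/2}^{\rho_h/\lambda}\frac{s\,dr}{r^{1+s}}\le2s\log(2/\lambda)\,\rho_h^{-s},\\
\int\min\Big(1,\frac r\rho\Big)\,d\mu(r)&\le\int_0^\infty\min\Big(1,\frac r{\rho_h}\Big)\frac{s\,dr}{r^{1+s}}=\frac{\rho_h^{-s}}{1-s}\le2\rho_h^{-s}.
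\end{align*}
Integrate \eqref{eq:onescale} against $\mu$ over $[h,1]$. On $(1,\infty)$, which has $\mu$-measure $1$, bound the left-hand side of \eqref{eq:onescale} by $\|f\|_2^2$. For the finite quantity $E=\int\rho_h^{-s}|f|^2$ this gives
\[
E\le\|f\|_2^2+\big(2C_1As\log(2/\lambda)+2C_1\eta\big)E=\|f\|_2^2+\tfrac12E .
\]
Thus $h^{-s}\|f\|^2_{L^2(X(h))}\le E\le2\|f\|_2^2$.

It remains to check that $s/2\ge\beta$. Note that $\Lambda\ge(\log2)^2$. We have $\log G\le C\Lambda$, and $\kappa^{-1}\le e^{C\Lambda}$ by \eqref{eq:kappa}. Hence
\[
\log(2/s)=\kappa^{-1}\log(8C_1G^4)+\log\big(16C_1\log(2/\lambda)\big)\le e^{C\Lambda}.\qedhere
\]
\end{proof}

\section{Geometry of $X$ and $Y$}\label{sec:geom}

\subsection{Regular sets}
Cubes are closed, with sides parallel to the axes. We use the notion of regularity from \cite{BD,HS}.

\begin{definition}\label{def:reg}
Let $0<\delta<k$, $C_R\ge1$ and $0<\alpha_0\le\alpha_1$. A nonempty closed set $Z\subset\R^k$ is {\it $\delta$-regular with constant $C_R$ on scales $\alpha_0$ to $\alpha_1$} if it carries a Borel measure $\mu_Z$ with the following property. Every cube $I$ of side $r\in[\alpha_0,\alpha_1]$ satisfies $\mu_Z(I)\le C_Rr^\delta$, and also $\mu_Z(I)\ge C_R^{-1}r^\delta$ if its center lies in $Z$.
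\end{definition}

All we need is the standard volume bound; compare \cite[Section~2.2]{BD}.

\begin{lemma}\label{lem:volume}
Let $Z\subset[-2\alpha_1,2\alpha_1]^k$ be as in Definition~\ref{def:reg}. If $t\ge\alpha_0$, $M\ge1$, and $Q$ is a cube of side $Mt$, then
\[
|Z(t)\cap Q|\le64^kC_R^2M^\delta t^k .
\]
In particular, $|Z(t)\cap Q|\le\frac12|Q|$ if $M\ge M(k,\delta):=(2\cdot64^kC_R^2)^{1/(k-\delta)}$.
\end{lemma}

\begin{proof}
If $t>\alpha_1$, then $Z(t)\subset[-3t,3t]^k$ and the bound is clear. Let $t\le\alpha_1$. Since $4^k$ cubes of side $\alpha_1$ cover $Z$, we have $\mu_Z(I)\le4^kC_Rr^\delta$ for every cube $I$ of side $r\ge\alpha_0$.

Write $3Q$ and $4Q$ for the concentric dilates of $Q$. Take a maximal family $z_1,\dots,z_J\in Z\cap3Q$ with mutual distances greater than $t$ in the maximum norm. The cubes of side $t$ centered at these points are disjoint and lie in $4Q$. Hence $JC_R^{-1}t^\delta\le4^kC_R(4Mt)^\delta$, and so $J\le16^kC_R^2M^\delta$. The cubes of side $4t$ with the same centers cover $Z(t)\cap Q$.
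\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}
Put
\[
\lambda=\frac1{2\sqrt d\,M(d,\delta)},\qquad h=\frac1{2\lambda N},\qquad K=\frac{d\,M(1,\delta_1)}{\eps_0}.
\]
Let $x\in\R^d$ and $r\ge h$, and set $t=2\lambda r\ge N^{-1}$. By Lemma~\ref{lem:volume}, the cube of side $M(d,\delta)t=r/\sqrt d$ centered at $x$ contains a point outside $X(t)$. So $X$ has $\lambda$-holes down to scale $h$.

Next, define linear forms $\pi_i$ by $\xi=\sum_i\pi_i(\xi)\vec e_i$. Hadamard's inequality shows that $\eps_0\le1$. Together with Cramer's rule and the triangle inequality, it also gives
\begin{equation}\label{eq:coords}
|\xi|/d\le\max_i|\pi_i(\xi)|\le|\xi|/\eps_0 .
\end{equation}
Let $t\ge1$, and let $\tau$ be a segment of length $Kt$. By \eqref{eq:coords}, some $\pi_i$ maps $\tau$ affinely onto an interval of length at least $Kt/d=M(1,\delta_1)\,t/\eps_0$. It maps $Y(t)$ into $Y_i(t/\eps_0)$, which by Lemma~\ref{lem:volume} fills at most half of that interval. So $Y$ is $(K,\frac12)$-sparse.

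Theorem~\ref{thm:general} now applies, with
\[
\log(1/\lambda)\le\Lambda\le C\,\eps_0^{-2}(128\,C_R^2)^{\frac2{1-\delta_1}}\,\frac{\log(2C_R)}{d-\delta}.
\]
Call its exponent $\beta'$. The lower bound on $\Lambda$ gives $\beta'\le e^{-1/\lambda}$, hence $(2\lambda)^{-\beta'}\le\sqrt2$ and $\|f\|_{L^2(X)}\le2N^{-\beta'}\|f\|_2$. The upper bound shows that $\beta'$ is at least the number in \eqref{eq:beta}, for a suitable $C_0$.

Finally, put $p=2/(1-\delta_1)\ge2$ and $T=C_R^2/(\iota\,\delta_1(1-\delta_1))\ge128\,C_R^2C_0/\eps_0$. Then
\[
T^p\ge C_0\,\eps_0^{-2}(128\,C_R^2)^p,\qquad T^{\frac p{d-\delta}}\ge\frac{p\log T}{d-\delta}\ge\frac{\log(2C_R)}{d-\delta}.
\]
Multiplying these inequalities gives \eqref{eq:betaHS}. \qed

\medskip

For Corollary~\ref{cor:union}, partition $\supp(\hat f)$ into $m$ measurable pieces, each contained in one of the covering sets. This splits $f$ into orthogonal functions $f_1,\dots,f_m$. Apply Theorem~\ref{thm:main} to each, and use $\sum_j\|f_j\|_2\le\sqrt m\,\|f\|_2$.

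\begin{rmk}\label{rmk:exponent}
The power printed in the 2018 text of \cite{HS} is $\frac{6-2\delta}{(1-\delta_1)(2-\delta)}=p\big(1+\frac1{2-\delta}\big)$, while that in \eqref{eq:betaHS} is $p\big(1+\frac1{d-\delta}\big)$. The difference arises because Section~6.3 there uses the planar value of the constant $L$ from Lemma~A.4.

For $d\ge3$ the printed formula cannot hold for all $\delta$. It is undefined at $\delta=2$, and it keeps $\beta$ bounded away from $0$ as $\delta\to d$ with the other parameters fixed. To see that the latter is impossible, let $X$ be the $N^{-1}$-neighborhood of the $d$-th power of a two-piece self-similar Cantor set in $[-\frac12,\frac12]$ of dimension $\delta/d$. Its regularity constant stays bounded as $\delta\to d$, and $|X|\ge C^{-1}N^{\delta-d}$. Let $Y$ contain a fixed cube, and take a fixed $f$ with Fourier support in that cube and $|f|\ge1$ on $[-1,1]^d$. Letting $N\to\infty$ forces $\beta\le(d-\delta)/2$.
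\end{rmk}

\subsection{Distortion by diffeomorphisms}
We prove Theorem~\ref{thm:distort}. Here constants may depend on $d,\eps_0,D_0$. Put $Z=\Phi(Y)$ and $Q=[-N,N]^d$. We claim that for $K,t\ge1$, every segment $\tau$ of length $Kt$ satisfies
\begin{equation}\label{eq:curved}
|\tau\cap Z(t)|\le C\,C_R^2K^{\delta_1}t .
\end{equation}
Granting this, $Z$ is $(K,\frac12)$-sparse for $K=(2C\,C_R^2)^{1/(1-\delta_1)}$, and we conclude as in Section~\ref{sec:mainproof}.

The set in \eqref{eq:curved} lies in the segment $\tau'=\tau\cap Q(t)$, so we may assume $|\tau'|\ge4t$. Moving each endpoint of $\tau'$ by at most $t$ produces a segment $\tau''\subset Q$ with $\frac12|\tau'|\le|\tau''|\le\frac32|\tau'|$. The affine map from $\tau'$ onto $\tau''$ moves every point by at most $t$. Hence $|\tau\cap Z(t)|\le2|\tau''\cap Z(2t)|$.

Parametrize $\tau''$ by arc length as $\xi(u)$, and set $c_i(u)=\pi_i(\Phi^{-1}(\xi(u)))$. By \eqref{eq:coords} and the bounds on $\Phi$,
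\[
C^{-1}\le\max_i|c_i'(u)|\le C,\qquad\max_i|c_i''(u)|\le C/N .
\]
Since $|\tau''|\le2\sqrt d\,N$, the parameter interval splits into at most $C$ intervals $J$, on each of which a single $c_i$ is monotone with $|c_i'|\ge C^{-1}$. The map $\Phi^{-1}$ is Lipschitz on the convex set $Q$. So for a large constant $C_2$, the condition $\xi(u)\in Z(2t)$ implies $c_i(u)\in Y_i(C_2t)$, and $c_i(J)$ lies in an interval of length $KC_2t$. Lemma~\ref{lem:volume} and a change of variables now give
\[
|\{u\in J:\xi(u)\in Z(2t)\}|\le C\,C_R^2K^{\delta_1}t .
\]
Summing over $J$ proves \eqref{eq:curved}. \qed

\subsection{Line porous sets}
We prove Theorem~\ref{thm:cohen}, assuming as we may that $X$ and $Y$ are nonempty. The set $X$ has $\frac\nu2$-holes down to scale $h$; the endpoint cases $r=h$ and $r=1$ follow by compactness. We claim that $Y$ is $(12d/\nu,\nu/2)$-sparse. Let $t\ge1$ and $R=2t/\nu>1$, and let $\tau$ be a segment of length $12dt/\nu=6dR$.

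If $R<h^{-1}$, cut $\tau$ into $6d$ segments of length $R$. Each contains a point at distance at least $2t$ from $Y$, and therefore a subset of length $t=\nu R/2$ outside $Y(t)$. If $R\ge h^{-1}$, then $Y(t)$ has diameter at most $2\sqrt d\,R+2t\le3dR$, so it misses at least half of $\tau$.

This proves the claim, and Theorem~\ref{thm:general} applies with $\Lambda\le C\nu^{-4}|\log\nu|^2$. \qed

\end{document}
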